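\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\PP{\mathcal{P}}
\def\A{\mathcal{A}}
\def\eps{\varepsilon}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\ent{\operatorname{ent}}
\newcommand\Ent{\operatorname{Ent}}
\newcommand\range{\operatorname{Range}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{The Exact Asymptotic Range of Random Lipschitz Functions\\ in Dimensions Three and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study uniformly sampled homomorphism height functions and integer-valued $M$-Lipschitz functions on the torus $\Z_n^d$, pinned at one vertex. For homomorphisms and for $M=1$, Peled showed that the number of values taken is of order $(\log n)^{1/d}$ when $d$ is sufficiently large. We prove that for every $d\ge3$ and every $M$ this number is
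\[
(2+o(1))\,(d\log n/\kappa)^{1/d}
\]
with high probability, where $\kappa\in(0,\infty)$ is the capacity of a point with respect to the surface tension of the model. We also show that the height at a vertex is at least $t$ with probability at most $\exp(-ct^d)$, and that the exact rate, far from the pinned vertex, is $2^{1-d}\kappa t^d$. For homomorphisms and for $M=1$ the upper bounds extend to arbitrary non-positive boundary conditions.

The proof constructs a local observable which acts as an approximately conserved flux. Reflection positivity shows that this flux is small, and the four functions theorem shows that it controls the mean slope.
\end{abstract}

\section{Introduction}

Let $G=\Z_n^d$ be the discrete torus, with $n$ even. A function $f:G\to\Z$ is a \emph{homomorphism height function} if it changes by exactly one along each edge. For an integer $M\ge1$, it is \emph{$M$-Lipschitz} if it changes by at most $M$ along each edge. A boundary condition, or BC, consists of a non-empty set $B\subseteq G$ and values $\mu:B\to\Z$. We always assume that some function of the model equals $\mu$ on $B$, and we sample $f$ uniformly among all such functions. The \emph{one-point BC at $b$} is the requirement $f(b)=0$. We write $\range(f)$ for the number of values of $f$.

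The main result of Peled \cite[Theorem 1.1]{P17} treats homomorphisms and $1$-Lipschitz functions on $\Z_n^d$ when $d$ exceeds a large constant. It gives $\P(f(x)\ge t)\le\exp(-c_dt^d)$ for non-positive boundary values. Together with a lower bound of Benjamini, Yadin and Yehudayoff \cite{BYY07}, it shows that under the one-point BC the range lies between two constant multiples of $(\log n)^{1/d}$. Peled asked whether flatness holds for all $d\ge3$, and what happens for general $M$ \cite[Section 7, Questions 2 and 3]{P17}. We answer both questions for $d\ge3$, and we determine the exact leading order of the tail and of the range.

\begin{theorem}\label{thm:main}
Let $d\ge3$, and consider the homomorphism model or the $M$-Lipschitz model for any $M\ge1$. The constant $\kappa$ defined in \eqref{eq:kappa} below is positive and finite. If $f$ is sampled on $\Z_n^d$ with the one-point BC at $b$, then the following hold.
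\begin{enumerate}
\item[(a)] There is $c>0$, depending only on $d$ and the model, such that
\[
\P(f(x)\ge t)\le\exp(-ct^d)\qquad\text{for all even $n$, all $x$ and all $t\ge1$.}
\]
\item[(b)] If $t\to\infty$ and $d_G(x,b)/t\to\infty$, where $d_G$ is the graph distance, then
\[
\P(f(x)\ge t)=\exp\big(-(2^{1-d}\kappa+o(1))\,t^d\big).
\]
The upper bound holds uniformly in $x$ whenever $t\to\infty$ and $n/t\to\infty$.
\item[(c)] Let $r_n:=(d\log n/\kappa)^{1/d}$. As $n\to\infty$, in probability,
\[
\frac{\max f}{r_n}\to1,\qquad\frac{\min f}{r_n}\to-1,\qquad\frac{\range(f)}{r_n}\to2.
\]
\end{enumerate}
\end{theorem}

For the two models of \cite{P17} we also treat all the boundary conditions allowed there.

\begin{theorem}\label{thm:BC}
Let $d\ge3$, and consider the homomorphism or the $1$-Lipschitz model. Part (a) of Theorem~\ref{thm:main} and the upper bound in part (b) hold uniformly over all BC with $\mu\le0$. If $\mu\equiv0$ then, uniformly in $B$,
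\[
\P\big(\range(f)\ge C\log^{1/d}n\big)\le n^{-4d}\qquad\text{and}\qquad\P\big(\range(f)\ge(2+\eps)r_n\big)\to0
\]
for some $C=C(d)$ and every $\eps>0$. If in addition $|B|\le n^d/\log^2n$, then part (c) holds.
\end{theorem}

The condition $d\ge3$ cannot be relaxed, since homomorphisms are delocalized in two dimensions \cite{CPST21,DHLRR22}. The theorem of \cite{P17} also covers the enhanced tori $\Z_n^d\times\Z_2^{d_0}$ with $d\ge2$ and $d_0$ large, which we do not discuss.

We close the introduction with some comments on earlier work. Localization in all dimensions $d\ge3$ is classical for some special interactions, such as the discrete Gaussian one; see \cite{BFL82}. The infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS76} uses reflections through edges, and hence a positive definite edge weight. Our models do not have this property. Peled and Spinka \cite{PS20} used contour methods to treat $M$-Lipschitz functions when $d$ is large compared with $M$. Adhikari, Gheissari and Peled \cite{AGP26} recently proved localization, also at certain non-zero slopes, when two coordinate directions are at low temperature. Their paper also surveys the subject. Precise results on the maximum were obtained at low temperature by Lubetzky, Martinelli and Sly \cite{LMS16} for planar height functions, and by Gheissari and Lubetzky \cite{GL22} for Ising interfaces. As in those works, we obtain the maximum from the large deviation cost of a single peak. The models here, however, have no small parameter.

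\section{Results and discussion}

\subsection{Definitions}

Fix $d\ge3$ and one of the models. Constants $C,c>0$ depend only on these and may change from line to line. For the Lipschitz model put $Z_v:=\Z$. For the homomorphism model put $M:=1$ and $Z_v:=v_1+\dots+v_d+2\Z$. In both cases, a \emph{height function} on a subgraph of $\Z^d$ or $G$ is a function $h$ with $h(v)\in Z_v$ which changes by at most $M$ along edges. The maximum and the minimum of two height functions are again height functions. If a real function $\psi$ changes by at most $M$ along edges, then
\[
[\psi](v):=\max\{z\in Z_v\ |\ z\le\psi(v)\}
\]
is a height function.

Let $\Omega$ be the set of height functions on $G$, where two functions differing by a constant are identified. Let $h$ be uniform on $\Omega$ under $\P$. Then $h-h(b)$ is a sample with the one-point BC at $b$. The law of the increments of $h$ is invariant under the automorphisms of $G$ and under $h\mapsto-h$.

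A \emph{box} $Q$ is a product of integer intervals. Its side lengths are counted in edges, and $\partial Q$ is the set of its vertices with an extremal coordinate. The other vertices form its interior. We let $\Ext(Q,\tau)$ be the set of height functions on $Q$ which equal $\tau$ on $\partial Q$, and call $\tau$ \emph{extendable} if this set is non-empty.

\subsection{The constant $\kappa$}

For a slope $u\in[-M,M]^d$ let
\[
\ent_R(u):=R^{-d}\log\big|\Ext([0,R]^d,[v\mapsto u\cdot v])\big|,\qquad\ent(u):=\lim_{R\to\infty}\ent_R(u).
\]
We recall in Section~\ref{sec:tension} why the limit exists and is continuous, concave and even. Thus the \emph{surface tension} $\sigma(u):=\ent(0)-\ent(u)$ is bounded and non-negative. A \emph{profile} is a real function, on $\R^d$ or on a cube in it, which is $M$-Lipschitz for the $\ell^1$ norm. Define
\begin{equation}\label{eq:kappa}
\kappa:=\inf\Big\{\int_{\R^d}\sigma(\nabla\varphi)\ \Big|\ \varphi\text{ is a compactly supported profile with }\varphi(0)=1\Big\}.
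\end{equation}
Clearly $\kappa<\infty$. By scaling, the infimum under the condition $\varphi(0)=a\ge0$ is $\kappa a^d$. The rate $2^{1-d}\kappa t^d=2\kappa(t/2)^d$ in Theorem~\ref{thm:main} is the cost of a peak of height $t/2$ at $x$ together with a pit of depth $t/2$ at $b$.

\subsection{The energy theorem}

Let $o:=(0,\dots,0)$ and $o':=(n/2,\dots,n/2)$. For $\lambda\ge0$ define
\[
\Lambda(\lambda):=\log\E e^{\lambda(h(o)-h(o'))},\qquad\nu(h):=e^{\lambda(h(o)-h(o'))-\Lambda(\lambda)}\,\P(h).
\]
Let $\bar h$ be the average of $h$ on the sublattice $G_2:=(2\Z_n)^d$, and let $m(v):=\E_\nu[h(v)-\bar h]$ be the mean shape under $\nu$. The relative entropy of $\nu$ with respect to $\P$ is
\begin{equation}\label{eq:H}
H=\lambda\big(m(o)-m(o')\big)-\Lambda(\lambda).
\end{equation}
All our upper bounds come from the following estimate.

\begin{theorem}\label{thm:energy}
For all even $n$ and all $\lambda\ge0$,
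\[
\sum_{y\in G}\sum_{i=1}^d|m(y+e_i)-m(y-e_i)|^{5/2}\le C(1+H).
\]
\end{theorem}

What matters about the exponent $5/2$ is that it is larger than $2$ and smaller than $d$.

\subsection{Proof sketch and reader's guide}

{\bf A flux.} For a real-valued surface with a smooth potential $V$, the observable $V'(\nabla h)$ has divergence of mean zero. We build a substitute for it. Cut a cube of radius $R$ around $y$ into two halves, and push the surface upward at $y$ on the common face. The flux $W$ through a half measures how its number of extensions responds to the push. Conditionally on the outside of the cube, the fluxes through the two halves nearly cancel in mean. The cancellation fails only if the surface is almost maximally steep somewhere in the cube, which has probability at most $\exp(-cR^d)$. On the other hand $|W|\le\exp(o(R^d))$. The gap between these two bounds is what lets us handle the hard constraints.

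{\bf The flux is small and controls the slope.} Reflecting in the common face places a flux next to its mirror image, and the pair can then be integrated out. This gives a sub-Gaussian bound for sums of fluxes, using only reflections through vertices. Under $\nu$, the half of the torus containing $o$ stochastically dominates the mirror image of the other half. A quantitative form of this domination bounds the slope of $m$ by the mean flux.

{\bf Height and range.} By the Sobolev inequality, Theorem~\ref{thm:energy} forces $m$ to be of size at most $C(1+H)^{1/d}$, and to be much smaller outside a bounded number of balls of that radius. The first fact gives the tail bound. The second confines the large deviation problem to two cubes, where the variational principle applies.

{\bf Reader's guide.} Section~\ref{sec:prelim} collects the tools and proves two estimates on the hard constraints. Section~\ref{sec:energy} proves Theorem~\ref{thm:energy}. Theorems~\ref{thm:main} and~\ref{thm:BC} are deduced in Section~\ref{sec:range}. Section~\ref{sec:open} lists some open questions.

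\section{Preliminaries}\label{sec:prelim}

We assume throughout that $n$ is large. For bounded $n$, the non-asymptotic claims follow by adjusting constants.

{\bf Reflection positivity.} Given a coordinate $i$ and $j\in\Z_n$, the set $\Pi:=\{v\ |\ v_i\in\{j,j+n/2\}\}$ cuts $G$ into two closed halves $G_+$ and $G_-$. They are exchanged by the reflection $\theta:v_i\mapsto2j-v_i$. Given $h|_\Pi$, the functions $h|_{G_+}$ and $(h\circ\theta)|_{G_+}$ are independent and identically distributed. Hence, if $F_\pm$ depends only on the increments in $G_\pm$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:RP}
\E[F_+F_-]\le\E[F_+\,\theta F_+]^{1/2}\,\E[F_-\,\theta F_-]^{1/2}.
\end{equation}
A standard consequence is the chessboard estimate \cite{FILS78,B09}. If the events $E_1,\dots,E_k$ depend on the increments in $k$ distinct unit cubes, then
\begin{equation}\label{eq:chess}
\P(E_1\cap\dots\cap E_k)\le\prod_{l=1}^k\P(E_l^*)^{1/n^d}.
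\end{equation}
Here $E^*$ is the intersection of the $n^d$ images of $E$ under the group generated by the reflections.

{\bf Monotonicity.} We use the four functions theorem of Ahlswede and Daykin \cite{AD78} in the following form. Let $\A,\A'$ be finite sets of height functions on a common graph. Let $w_+$ be an increasing and $w_-$ a decreasing non-negative weight. Then
\begin{equation}\label{eq:AD}
w_+(\A)\,w_-(\A')\le w_+(\A\vee\A')\,w_-(\A\wedge\A'),
\end{equation}
where $\A\vee\A':=\{g\vee g'\ |\ g\in\A,\ g'\in\A'\}$ and $\A\wedge\A'$ is defined likewise.

{\bf Entropy.} For every function $F$ on $\Omega$, Jensen's inequality gives
\begin{equation}\label{eq:entropy}
\E_\nu F\le H+\log\E e^F.
\end{equation}

{\bf Changing boundary values.} Values $\tau(w)\in Z_w$ on $\partial Q$ are extendable if and only if $|\tau(v)-\tau(w)|\le M|v-w|_1$ for all $v,w\in\partial Q$. In that case the least extension is
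\[
\underline\tau(v):=\max_{w\in\partial Q}\big(\tau(w)-M|v-w|_1\big).
\]
The next lemma is a quantitative form of a continuity property familiar from \cite{CKP01}. It is important that it applies to all extendable boundary values, however steep.

\begin{lemma}\label{lem:cont}
Let $Q$ be a box with sides at most $2R$ and let $k\ge1$. Let $\tau,\tau'$ be extendable, with $|\tau-\tau'|\le k$. Then there is a map $\Ext(Q,\tau)\to\Ext(Q,\tau')$ which changes each value by at most $k$ and whose fibers have size at most $\exp(C(k/R)^{1/3}R^d)$.
\end{lemma}

\begin{proof}
We may take $k$ to be an integer. By passing through $\tau\vee\tau'$ and using the symmetry $g\mapsto-g$, we may also assume $\tau\le\tau'$. Then $\underline\tau\le\underline{\tau'}\le\underline\tau+k$, and we use the map $g\mapsto g\vee\underline{\tau'}$. The function $g$ is determined by its image together with $\tilde g:=\min(g-\underline\tau,k)$. Indeed, $g=\underline\tau+\tilde g$ where $\tilde g<k$, and $g$ equals its image elsewhere. So it suffices to count the possibilities for $\tilde g$.

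Let $\ell:=\lceil k^{1/3}R^{2/3}\rceil$. A \emph{run} is a maximal directed axis-parallel segment, of length at least $\ell$, along which $\underline\tau$ increases by $M$ at each step. A vertex lies in at most $2d$ runs. Every $v$ at distance at least $\ell$ from $\partial Q$ lies in some run. To see this, take $w$ attaining the maximum in the definition of $\underline\tau(v)$, and move from $v$ towards $w$ in a coordinate in which they differ by at least $\ell$.

Along a run, $\tilde g$ is non-increasing with values in $\{0,\dots,k\}$. On a run with $j$ vertices it therefore has at most
\[
\binom{j+k}{k}=\sum_l\binom jl\binom kl\le e^{2\sqrt{jk}}\le e^{2j\sqrt{k/\ell}}
\]
possibilities. There are at most $C\ell R^{d-1}$ vertices within distance $\ell$ of $\partial Q$. Since $\tilde g$ vanishes on $\partial Q$ and changes by at most $2M$ along edges, each of them contributes a factor of at most $4M+1$. The total is at most $\exp(CR^d(\sqrt{k/\ell}+\ell/R))$, as required.
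\end{proof}

{\bf Steep boxes.} Let $R$ be even with $R_0\le R\le n/10$, where $R_0$ is a large constant, and put $Q_y:=y+[-R,R]^d$. A box $Q\subseteq Q_y$ is \emph{steep} if it contains $v,w$ with
\[
|v-w|_\infty\ge R/2\qquad\text{and}\qquad|h(v)-h(w)|>M(|v-w|_1-2).
\]
Let $S_y$ be the indicator that $Q_y$ is steep. Chessboard estimates were used to control nearly extremal gradients by Mi\l o\'s and Peled \cite{MP15}, and we use them in the same spirit.

\begin{lemma}\label{lem:steep}
If the cubes $(Q_y)_{y\in Y}$ are disjoint, then $\E\prod_{y\in Y}S_y\le\exp(-cR^d|Y|)$. Consequently,
\begin{equation}\label{eq:steep}
\sum_{y\in Y}\E_\nu S_y\le H+2|Y|e^{-cR^d}.
\end{equation}
\end{lemma}

\begin{proof}
For $e\in\{\pm e_1,\dots,\pm e_d\}$, call a unit cube \emph{$e$-tight} if $h$ increases by $M$ along all its edges in direction $e$. If $E$ is this event, then $E^*$ determines all increments parallel to $e$. So $E^*$ has at most $(2M+1)^{n^{d-1}}$ elements. Also $|\Omega|\ge2^{n^d/2}$, as one sees by placing $0$ on even vertices and $\pm1$ on odd ones. Thus $\P(E^*)^{1/n^d}\le3/4$ for large $n$.

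Suppose $Q_y$ is steep. Some shortest path between the two witnessing vertices contains a straight segment of length $R/2$. Along this segment, directed by a suitable $e$, the height increases by more than $M(R/2-2)$. Let $r:=\lfloor\eta R\rfloor$ for a small constant $\eta>0$. Choose a tube in $Q_y$ with sides $R/2,r,\dots,r$ which has this segment as an edge. Along each parallel line of the tube the height increases by more than $M(R/2-2dr)$. Hence at most $2dMr$ edges of the line have increment smaller than $M$. Of the $J:=r^{d-1}R/2$ unit cubes of the tube, at most $2^ddMr^d$ therefore fail to be $e$-tight. This is at most $J/100$ if $\eta$ is small.

For each $y\in Y$, take a union bound over the directed tube and over the set of its tight cubes. By \eqref{eq:chess},
\[
\E\prod_{y\in Y}S_y\le\Big(CR^d\,(3/4)^{0.99J}\sum_{l\le J/100}\binom Jl\Big)^{|Y|}\le\big(CR^de^{-J/5}\big)^{|Y|}.
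\]
This proves the first claim. Expanding $\prod_y(1+(\exp(1)-1)S_y)$ now gives $\E\exp(\sum_yS_y)\le(1+2e^{-cR^d})^{|Y|}$, and \eqref{eq:steep} follows from \eqref{eq:entropy}.
\end{proof}

\section{Proof of the Energy Theorem}\label{sec:energy}

\subsection{Definition of the flux}

Fix $R$ as above, a vertex $y$ and a direction $e\in\{\pm e_1,\dots,\pm e_d\}$. Let
\[
Q^\pm:=\{v\in Q_y\ |\ \pm(v-y)\cdot e\ge0\},\qquad F:=Q^+\cap Q^-,
\]
and let $S^\pm\le S_y$ be the indicator that $Q^\pm$ is steep. The \emph{push} of a height function $X$ on $F$ is the height function
\[
\pi X(v):=\max\big(X(v),\ X(y)+2M-M|v-y|_1\big).
\]
It satisfies $X\le\pi X\le X+2M$ and $\pi X(y)=X(y)+2M$. Let $N^\pm(X)$ be the number, possibly zero, of height functions on $Q^\pm$ which equal $X$ on $F$ and equal $h$ on $\partial Q_y\cap Q^\pm$. Taking $X=h|_F$, define
\[
U^\pm:=\frac{N^\pm(\pi X)}{N^\pm(X)},\qquad D^\pm:=\sum_{X':\,\pi X'=X}\frac{N^\pm(X')}{N^\pm(X)}.
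\]
These are functions of the increments of $h$ in $Q^\pm$. Write $\E_y$ for the conditional expectation under $\P$ given $h$ outside the interior of $Q_y$.

\begin{lemma}\label{lem:flux}
There is a constant $C_1$ such that, with $K:=\exp(C_1R^{d-1/3})$,
\begin{gather}
0\le D^\pm\le K,\qquad(1-S^\pm)/K\le U^\pm\le K,\label{eq:size}\\
-K\,\E_yS^\pm\le\E_y[U^\pm-D^\mp]\le K\,\E_yS^\mp.\label{eq:balance}
\end{gather}
\end{lemma}

\begin{proof}
We first show that if $Q^+$ is not steep and $X=h|_F$, then
\begin{enumerate}
\item[(i)] $N^+(\pi X)>0$;
\item[(ii)] $N^+(X')>0$ whenever $\pi X'=X$ and $N^-(X')>0$.
\end{enumerate}
Every $w\in\partial Q_y\cap Q^+$ has $|w-y|_\infty=R$, so $h(w)\ge h(y)+2M-M|w-y|_1$. Hence $h\vee(h(y)+2M-M|\cdot-y|_1)$ is counted by $N^+(\pi X)$, which gives (i).

For (ii), the assumption $N^-(X')>0$ implies that $X'=h$ on $F\cap\partial Q_y$. It remains to check that $|X'(v)-h(w)|\le M|v-w|_1$ when $X'(v)\ne X(v)$ and $w\in\partial Q_y\cap Q^+$. Such a vertex $v$ satisfies $h(v)=h(y)-M|v-y|_1$. As $Q^+$ is not steep, $|v-y|_\infty<R/2$, and so $|v-w|_\infty\ge R/2$. Therefore $|h(v)-h(w)|\le M(|v-w|_1-2)$. This suffices, since $|X'(v)-h(v)|\le2M$. Statements (i) and (ii) also hold with the signs exchanged.

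By Lemma~\ref{lem:cont}, each non-zero ratio in the definitions of $U^\pm$ and $D^\pm$ lies between $\exp(-CR^{d-1/3})$ and $\exp(CR^{d-1/3})$. The sum defining $D^\pm$ has at most $(2M+1)^{|F|}\le\exp(CR^{d-1})$ terms. Together with (i), this gives \eqref{eq:size}.

Under $\E_y$, the restriction $h|_F$ equals $X$ with probability $N^+(X)N^-(X)/Z$, where $Z$ is a normalizing constant. Let
\[
\Sigma:=\frac1Z\sum_XN^+(\pi X)N^-(X),
\]
the sum being over those $X$ for which all four numbers $N^\pm(X)$, $N^\pm(\pi X)$ are positive. Then $\Sigma$ is the contribution to $\E_yU^+$ of the event $\{N^-(\pi(h|_F))>0\}$. By (i), this event occurs whenever $S^-=0$. Similarly, $\Sigma$ is the contribution to $\E_yD^-$ of the terms $X'$ with $N^+(X')>0$. By (ii), there are no other non-zero terms when $S^+=0$. Hence
\[
\Sigma\le\E_yU^+\le\Sigma+K\E_yS^-,\qquad\Sigma\le\E_yD^-\le\Sigma+K\E_yS^+.
\]
This proves \eqref{eq:balance} for the upper signs. The other case is symmetric.
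\end{proof}

The \emph{flux} at $y$ in direction $e$ is
\[
W_{y,e}:=U^+-D^+-KS^+\in[-2K,K].
\]
It depends only on the increments in $Q^+$. Its definition commutes with reflections, and in particular $W_{y,-e}=U^--D^--KS^-$. From \eqref{eq:balance} we obtain
\begin{align}
\E_y[W_{y,e}+W_{y,-e}]&\le0,\label{eq:cancel}\\
\E_y[U^+-U^-]&\le\E_y[W_{y,e}+2KS_y].\label{eq:UW}
\end{align}

\subsection{The flux is small}

Fix a coordinate $i$. A \emph{slab} $\omega=(j,e,Y)$ consists of a point $j\in\Z_n$, a direction $e=\pm e_i$, and a non-empty set $Y\subseteq\{v\ |\ v_i=j\}$ whose cubes $Q_y$ are disjoint. Put $|\omega|:=|Y|$ and $W_\omega:=\sum_{y\in Y}W_{y,e}$. The \emph{arc} of $\omega$ is the closed arc of length $R$ in $\R/n\Z$ which starts at $j$ and runs in direction $e$. Thus $W_\omega$ depends only on vertices whose $i$th coordinate lies in this arc. A \emph{pattern} $\PP$ is a set of slabs whose arcs have disjoint interiors. Put $\|\PP\|:=\sum_{\omega\in\PP}|\omega|$ and $W_\PP:=\sum_{\omega\in\PP}W_\omega$.

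The next proof is modeled on the extremal argument for Gaussian domination; see \cite{FSS76,B09}.

\begin{proposition}\label{prop:small}
For every pattern $\PP$ and every $s>0$,
\[
\Phi(\PP):=\log\E e^{sW_\PP}\le5K^2s^2\|\PP\|.
\]
Consequently,
\begin{equation}\label{eq:small}
\E_\nu W_\PP\le5K\sqrt{\|\PP\|H}.
\end{equation}
\end{proposition}

\begin{proof}
Among the finitely many patterns, let $\PP$ maximize $\Phi(\PP)-5K^2s^2\|\PP\|$. It suffices to show that $\PP$ is empty, so suppose that it is not. Let $\E'$ be expectation under the measure proportional to $e^{sW_\PP}\P$. Choose $\omega=(j,e,Y)\in\PP$ to maximize $\E'W_\omega/\sqrt{|\omega|}$. We will reflect in the hyperplanes at $j$ and $j+n/2$.

No arc of $\PP$ has $j$ in its interior. At most one slab $\omega'\in\PP$ has $j+n/2$ in the interior of its arc, and $\omega'\ne\omega$. If there is none, interpret $|\omega'|$ and $W_{\omega'}$ as zero. Let $\rho:=\sqrt{|\omega'|/|\omega|}$. The choice of $\omega$ gives $\E'[\rho W_\omega-W_{\omega'}]\ge0$, so by Jensen's inequality
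\[
\Phi(\PP)\le\log\E\exp\big(s(W_\PP+\rho W_\omega-W_{\omega'})\big).
\]
Let $G_+$ be the half containing $\omega$. The slabs other than $\omega$ and $\omega'$ split into two sets, one in $G_+$ and one in $G_-$. Adjoining to each set its mirror image produces two patterns $\PP_+$ and $\PP_-$, with
\begin{equation}\label{eq:sizes}
\tfrac12\big(\|\PP_+\|+\|\PP_-\|\big)=\|\PP\|-|\omega|-|\omega'|.
\end{equation}
By \eqref{eq:RP},
\[
\Phi(\PP)\le\tfrac12\Phi(\PP_-)+\tfrac12\log\E\exp\Big(sW_{\PP_+}+s(1+\rho)\sum_{y\in Y}(W_{y,e}+W_{y,-e})\Big).
\]
In the last expectation, condition on $h$ outside the interiors of the cubes $(Q_y)_{y\in Y}$. This determines $W_{\PP_+}$, because the arcs of $\PP_+$ avoid $(j-R,j+R)$. The variables $W_{y,e}+W_{y,-e}$ become independent. Each lies in an interval of length $6K$, and each has non-positive mean by \eqref{eq:cancel}. By Hoeffding's lemma, together they contribute a factor of at most
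\[
\exp\big(\tfrac92K^2s^2(1+\rho)^2|\omega|\big)\le\exp\big(9K^2s^2(|\omega|+|\omega'|)\big).
\]
Therefore
\[
\Phi(\PP)\le\tfrac12\Phi(\PP_+)+\tfrac12\Phi(\PP_-)+\tfrac92K^2s^2(|\omega|+|\omega'|).
\]
In view of \eqref{eq:sizes}, this contradicts the maximality of $\PP$.

Finally, \eqref{eq:entropy} gives $\E_\nu W_\PP\le H/s+5K^2s\|\PP\|$, and optimizing over $s$ gives \eqref{eq:small}.
\end{proof}

\subsection{The flux controls the slope}

Suppose $y_i\notin\{0,n/2\}$. The hyperplanes at $y_i$ and $y_i+n/2$ then strictly separate $o$ from $o'$. Let $G_+$ be the half containing $o$, and let $e=e(y)\in\{\pm e_i\}$ point from $y$ into $G_+$. Note that $e(y)$ depends only on $y_i$.

\begin{proposition}\label{prop:slope}
If $y_i\notin\{0,n/2\}$ and $o,o'\notin Q_y$, then
\[
0\le m(y+e)-m(y-e)\le2MK\,\E_\nu[W_{y,e}+3KS_y].
\]
\end{proposition}

\begin{proof}
Condition on $h|_\Pi=\xi$, fixing the additive constant arbitrarily, and let $X:=\xi|_F$. Let $\A$ be the set of height functions on $G_+$ which extend $\xi$. Under $\nu$, the functions $h|_{G_+}$ and $(h\circ\theta)|_{G_+}$ have conditional laws on $\A$ proportional to
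\[
w_+(g):=e^{\lambda g(o)}\qquad\text{and}\qquad w_-(g):=e^{-\lambda g(\theta o')},
\]
respectively. Let $\A_k:=\{g\in\A\ |\ g(y+e)\ge k\}$ and $p_k^\pm:=w_\pm(\A_k)/w_\pm(\A)$. Applying \eqref{eq:AD} to $\A$ and $\A_k$ gives $p_k^+\ge p_k^-$. Hence
\[
\delta:=\E_\nu[h(y+e)-h(y-e)\ |\ \xi]=\sum_{k=X(y)-M+1}^{X(y)+M}(p_k^+-p_k^-)\in[0,2M].
\]

Let $\A'$ be the set of height functions on $G_+$ which equal $\pi X$ on $F$ and agree with some member of $\A$ outside the interior of $Q_y$. The weights do not depend on the values in $Q_y$. Grouping functions by their values outside the interior of $Q_y$, we therefore find
\[
u_\pm:=\E_\nu[U^\pm\ |\ \xi]=w_\pm(\A')/w_\pm(\A).
\]
Take $g\in\A_k$ and $g'\in\A'$. We have $g'\ge g$ on $\Pi$, and
\[
g'(y+e)\ge\pi X(y)-M=X(y)+M\ge g(y+e).
\]
So $g\wedge g'\in\A_k$. If $g'$ agrees with $g''\in\A$ outside the interior of $Q_y$, then $g\vee g'$ agrees there with $g\vee g''\in\A$. So $g\vee g'\in\A'$. Now \eqref{eq:AD} gives $w_+(\A_k)w_-(\A')\le w_+(\A')w_-(\A_k)$, that is,
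\[
p_k^+u_-\le p_k^-u_+.
\]
Taking $k=X(y)-M$ shows that $u_-\le u_+$. For every $k$ we then obtain
\[
u_+(p_k^+-p_k^-)\le p_k^+(u_+-u_-)\le u_+-u_-.
\]
Summing over $k$ gives $u_+\delta\le2M(u_+-u_-)$. By \eqref{eq:size} we have $1\le Ku_++\E_\nu[S_y\,|\,\xi]$, and hence
\[
\delta\le2MK(u_+-u_-)+2M\,\E_\nu[S_y\ |\ \xi].
\]
Average this over $\xi$. Since $o,o'\notin Q_y$, the measures $\nu$ and $\P$ have the same conditional law inside $Q_y$. So \eqref{eq:UW} gives $\E_\nu[U^+-U^-]\le\E_\nu[W_{y,e}+2KS_y]$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:energy}}

Fix $i$ and $u\in[n^{-d},2M]$, and let
\[
Y:=\{y\in G\ \big|\ |m(y+e_i)-m(y-e_i)|\ge u\}.
\]
The measure $\nu$ is invariant under $v_i\mapsto-v_i$, so $y_i\notin\{0,n/2\}$ for every $y\in Y$.

Let $R$ be even with $R_0\le R\le n/10$. Discard the at most $2(2R+1)^d$ vertices $y\in Y$ whose cube contains $o$ or $o'$. Cut $\Z_n$ into intervals of between $2R+1$ and $4R+1$ points, and color each point by its position in its interval. Distinct points of the same color are then more than $2R$ apart. Coloring every coordinate in this way splits the rest of $Y$ into at most $(4R+1)^d$ classes. Within a class the cubes $Q_y$ are disjoint, and the pairs $(y,e(y))$ form a pattern. Sum Proposition~\ref{prop:slope} over each class, and use \eqref{eq:small} and \eqref{eq:steep}. This gives
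\begin{equation}\label{eq:level}
u|Y|\le CR^dK^2\Big(1+H+\sqrt{|Y|H}+|Y|e^{-cR^d}\Big).
\end{equation}

Now let $R$ be the least even integer with $R^d\ge C_2\log(4M/u)$. Recall that $\log K=C_1R^{d-1/3}$. If the constant $C_2$ is large, then $R\ge R_0$ and the last term of \eqref{eq:level} contributes at most $e^{-cR^d/2}|Y|\le u|Y|/2$. We have $R\le n/10$ for large $n$, because $u\ge n^{-d}$. Since $\log(R^dK^2)=o(R^d)$, we also have $R^dK^2\le Cu^{-1/8}$. Thus $|Y|\le Cu^{-9/8}(1+H+\sqrt{|Y|H})$, which implies
\[
|Y|\le Cu^{-9/4}(1+H).
\]
Multiply by $(2u)^{5/2}$ and sum over $u=2^ln^{-d}\le2M$ with $l\ge0$. The sum is at most $C(1+H)$, since $5/2>9/4$. Differences smaller than $n^{-d}$ contribute at most $1$ in total. Summing over $i$ proves the theorem.\qed

\section{Height, Surface Tension and Range}\label{sec:range}

\subsection{Height}

Let $T:=(1+H)^{1/d}$, and let $q:=5d/(2d-5)$ be the Sobolev conjugate of $5/2$. For functions $g$ of mean zero on a discrete $d$-dimensional torus, the Sobolev inequality states that $\|g\|_q\le C\|\nabla g\|_{5/2}$. Here the norms are taken with counting measure, and $C$ does not depend on the side length. Apply this to $m$ on $G_2\cong\Z_{n/2}^d$. Since $2dq/5=q+d$, Theorem~\ref{thm:energy} gives
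\begin{equation}\label{eq:sobolev}
\sum_{v\in G_2}|m(v)|^q\le CT^{q+d}.
\end{equation}
The function $m$ changes by at most $M$ along edges, and $|m|\le dMn$. Consequently, for $a\ge C$,
\begin{equation}\label{eq:ball}
|m(v)|\ge a\quad\Longrightarrow\quad\sum_{w\in G_2,\ d_G(v,w)\le a/(2M)}|m(w)|^q\ge ca^{q+d}.
\end{equation}
Comparing with \eqref{eq:sobolev}, we get $\max|m|\le CT$. Jensen's inequality gives $\Lambda\ge0$, so \eqref{eq:H} yields $T^d\le1+C\lambda T$. Using \eqref{eq:H} once more, we conclude that
\begin{equation}\label{eq:T}
T\le C\lambda^{1/(d-1)}\qquad\text{and}\qquad\Lambda(\lambda)\le C\lambda^{d/(d-1)}\qquad\text{for }\lambda\ge1.
\end{equation}

The next lemma passes from $o,o'$ to arbitrary pairs. It is an inequality of the Messager--Miracle-Sol\'e type \cite{MMS77}.

\begin{lemma}\label{lem:antipode}
For all $x,b\in G$, $\lambda\ge0$ and $t\in\R$,
\[
\P(h(x)-h(b)\ge t)\le\exp\big(\Lambda(\lambda)-\lambda(t-dM)\big).
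\]
\end{lemma}

\begin{proof}
By symmetry we may assume that $x=o$ and $0\le b_i\le n/2$ for all $i$. Let $b_i'\in\{n/2-1,n/2\}$ have the parity of $b_i$. If $b_i'>b_i$, consider the reflection $\theta$ at $j=(b_i+b_i')/2$. The vertices $o$ and $b$ lie in the same half. Given $h|_\Pi$, the variables $e^{\lambda h(o)}$ and $e^{-\lambda h(b)}$ are non-positively correlated, by the FKG inequality. Under the same conditioning, $h(\theta b)$ has the law of $h(b)$ and is independent of $h(o)$. So replacing $b$ by $\theta b$ does not decrease $\E e^{\lambda(h(o)-h(b))}$. Doing this for each $i$ brings $b$ within distance $d$ of $o'$. The claim now follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
For $t\ge C$, combine Lemma~\ref{lem:antipode} with \eqref{eq:T}, taking $\lambda$ to be a small constant times $t^{d-1}$. For $1\le t\le C$ we have $\P(f(x)\ge t)\le1/2$ by symmetry.
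\end{proof}

\subsection{Surface tension}\label{sec:tension}

We need a version of the variational principle of \cite{CKP01,S05}; see also \cite{KMT19,LT20}. For completeness we derive it from Lemma~\ref{lem:cont}. Let $Q$ be a cube of side $R$, and let $\tau$ be extendable and within $k\ge1$ of an affine function of slope $u\in[-M,M]^d$. That lemma gives
\begin{equation}\label{eq:affine}
\big|R^{-d}\log|\Ext(Q,\tau)|-\ent_R(u)\big|\le C(k/R)^{1/3}.
\end{equation}
Pack a large cube with cubes of side $R$, and fix the values $[u\cdot v]$ outside their interiors. This shows that $\liminf_{R'\to\infty}\ent_{R'}(u)\ge\ent_R(u)-CR^{-1/3}$, so $\ent(u)$ exists. By \eqref{eq:affine} and the symmetry $g\mapsto-g$, the function $\ent$ is continuous and even.

For positive integers $A$ and $t$, put $I:=[-A,A]^d\subset\R^d$ and $I_t:=tI\cap\Z^d$. For a profile $\varphi$, put $\varphi_t(v):=t\varphi(v/t)$. Distances between functions are measured in the supremum norm.

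\begin{lemma}\label{lem:count}
Let $\varphi$ be a profile on $I$, let $\eps>0$, and put $\mathcal E(\varphi):=\int_I\ent(\nabla\varphi)$. There is $\delta\in(0,\eps)$ such that the following hold for large $t$.
\begin{enumerate}
\item[(i)] At least $\exp(t^d(\mathcal E(\varphi)-\eps))$ members of $\Ext(I_t,[\varphi_t])$ lie within $\eps t$ of $\varphi_t$.
\item[(ii)] At most $\exp(t^d(\mathcal E(\varphi)+\eps))$ height functions on $I_t$ lie within $\delta t$ of $\varphi_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta>0$ be small, and divide $I$ into cubes of side $r$. Call one of them \emph{good} if there is a slope $u\in[-M,M]^d$ with two properties. First, $\varphi$ is within $\eta r$ of an affine function of slope $u$ on the cube. Second, the average of $\ent(\nabla\varphi)$ over the cube is within $\eta$ of $\ent(u)$. By the differentiation theorems of Rademacher and Lebesgue, all but an $\eta$-fraction of the cubes are good when $r$ is small. Put $\delta:=\eta r$.

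After dilating by $t$, inscribe in each cube a lattice cube of side $\lfloor rt\rfloor-1$. Only $O(t^{d-1})$ vertices of $I_t$ are interior to none of these. They can be assigned values within $\delta t$ of $\varphi_t$ in $\exp(o(t^d))$ ways. Consider such an assignment which extends to a height function. Its extensions can be counted cube by cube. We use \eqref{eq:affine} in good cubes, and the trivial bounds $1$ and $\exp(C(rt)^d)$ in the others. The logarithm of the count is $t^d(\mathcal E(\varphi)+O(A^d\eta^{1/3})+o(1))$.

Summing over the assignments gives (ii). For (i), use the assignment $[\varphi_t]$, all of whose extensions lie within $Crt$ of $\varphi_t$.
\end{proof}

Given distinct slopes $u,u'$, apply part (i) to the profile
\[
\varphi(x)=\tfrac12(u+u')\cdot x+\operatorname{dist}\big(\tfrac12(u-u')\cdot x,\ r\Z\big),
\]
compare with \eqref{eq:affine}, and let $r\to0$. This gives $\frac12(\ent(u)+\ent(u'))\le\ent(\frac12(u+u'))$. Hence $\ent$ is concave, and its maximum is $s_0:=\ent(0)$. Below, $\Ent$ denotes Shannon entropy.

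\begin{lemma}\label{lem:shannon}
Fix $A$ and $\eps>0$, and let $t$ be large. For every random height function $g$ on $I_t$ with $g(0)=0$, there is a profile $\varphi$ on $I$ such that
\[
\varphi(0)=0,\qquad|\varphi_t-\E g|\le\eps t,\qquad\Ent(g)\le t^d\Big(s_0(2A)^d-\int_I\sigma(\nabla\varphi)+2\eps\Big).
\]
\end{lemma}

\begin{proof}
The profiles on $I$ which vanish at $0$ form a compact set. Cover it by finitely many balls, with centers $\varphi^j$ in this set and radii given by Lemma~\ref{lem:count}. By Lipschitz extension, $g=\psi_t$ for some profile $\psi$. Let $J$ be the index of a ball containing $\psi$. Part (ii) of that lemma gives $\Ent(g)\le O(1)+t^d(\E\,\mathcal E(\varphi^J)+\eps)$. Take $\varphi:=\E\varphi^J$ and use the concavity of $\ent$.
\end{proof}

In particular, a cube of side $2t$ carries at most $\exp((s_0+o(1))(2t)^d)$ height functions, counted modulo constants. This leads to the following estimate on the torus.

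\begin{lemma}\label{lem:pattern}
Let $\eps>0$, let $n\ge n_0(\eps)$ and let $1\le L\le n/10$. The probability that $h$ has prescribed increments in both $o+[-L,L]^d$ and $o'+[-L,L]^d$ is at most $\exp(-2(s_0-\eps)(2L)^d)$.
\end{lemma}

\begin{proof}
We first show that prescribed increments in one box, with sides $\ell_1,\dots,\ell_d\in[1,n]$, have probability at most $\exp(-(s_0-\eps)V)$, where $V:=\ell_1\cdots\ell_d$. If $\ell_i\le n/2$, apply \eqref{eq:RP} at a face of the box, with $F_-=1$. This bounds the probability by the square root of the probability of a similar event in which $\ell_i$ is doubled. We may therefore assume that all $\ell_i>n/2$.

Let $\eta>0$ and fix a large odd $r$. Cover all but $O(rn^{d-1})$ vertices of the complement of the box by at most $(n^d-V)/r^d$ disjoint cubes with $r^d$ vertices each. A configuration in our event is determined by its increments in these cubes and along $O(n^d/r^d+rn^{d-1})$ further edges. So the event has at most $\exp(s_0(n^d-V)+\eta n^d)$ elements. On the other hand,
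\[
|\Omega|\ge|\Ext([0,n]^d,[0])|\ge\exp((s_0-\eta)n^d).
\]
Since $V\ge2^{-d}n^d$, the claim follows by taking $\eta=2^{-d-1}\eps$.

For the two cubes, apply \eqref{eq:RP} with the hyperplanes $v_1\in\{L,L+n/2\}$. The cubes lie in different halves, and each forms a box of volume $2(2L)^d$ with its mirror image.
\end{proof}

Our last lemma produces peaks.

\begin{lemma}\label{lem:peak}
For every $\eps>0$ there are $A$ and $\delta>0$ such that the following holds for large $t$. If $\tau$ is extendable and within $\delta t$ of a constant $z$, and $g$ is uniform in $\Ext(I_t,\tau)$, then
\[
\P\big(g(0)\ge z+(1-3\eps)t\big)\ge\exp(-(\kappa+3\eps)t^d).
\]
The same bound holds for the event $\{g(0)\le z-(1-3\eps)t\}$.
\end{lemma}

\begin{proof}
After shifting by an even integer we may assume that $|z|\le1$. Choose $\varphi$ as in \eqref{eq:kappa} with $\int\sigma(\nabla\varphi)\le\kappa+\eps$, and choose $A$ so that $\varphi$ is supported in $I$. By Lemma~\ref{lem:count}(i), at least $\exp(t^d(s_0(2A)^d-\kappa-2\eps))$ members of $\Ext(I_t,[0])$ are at least $(1-\eps)t$ at the origin. Map them into $\Ext(I_t,\tau)$ using Lemma~\ref{lem:cont} with $k=2\delta t$, and bound $|\Ext(I_t,\tau)|$ using \eqref{eq:affine} with $u=0$. The errors in the exponent total $O(A^d\delta^{1/3}t^d)+o(t^d)$, and the value at the origin moves by at most $2\delta t$. Taking $\delta$ small proves the first bound. The second follows by symmetry.
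\end{proof}

\subsection{The exact tail}

In this section we prove Theorem~\ref{thm:main}(b) and the positivity of $\kappa$. It suffices to consider integer $t$.

{\bf Lower bound.} Fix $\eps>0$ and take $A$ and $\delta$ from Lemma~\ref{lem:peak}. When $d_G(x,b)/t$ is large, the cubes $x+I_t$ and $b+I_t$ are disjoint. By part (a) and a union bound, with probability at least $1/2$ all values of $h$ on their two boundaries are within $\delta t$ of each other. Given these values, the two interiors are independent. Asking for a peak at $x$ and a pit at $b$, we obtain
\[
\P\big(f(x)\ge2(1-3\eps)t\big)\ge\tfrac12\exp(-2(\kappa+3\eps)t^d).
\]
As $\eps$ is arbitrary, this is the required lower bound. Comparing it with part (a) shows that $\kappa>0$.

{\bf Upper bound.} Put $\gamma:=2^{1-d}\kappa$ and $\lambda:=d\gamma t^{d-1}$. By \eqref{eq:T} we have $T\le Ct$. Fix $\eps\in(0,1)$ and a large integer $A=A(\eps)$, and let $t$ and $n/t$ be large.

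We claim that there is $j\in\{1,\dots,A\}$ such that
\begin{equation}\label{eq:sphere}
m(v)\le\eps t\qquad\text{whenever }|v|_\infty=jt.
\end{equation}
Otherwise \eqref{eq:ball} applies, with $a=\eps t$, in $A$ disjoint balls. Then \eqref{eq:sobolev} gives $cA(\eps t)^{q+d}\le Ct^{q+d}$, which is false for large $A$.

Let $g$ be the restriction of $h-h(o)$ to $I_t$ under $\nu$, and let $\varphi$ be the profile given by Lemma~\ref{lem:shannon}. Put $\alpha:=m(o)/t$. By \eqref{eq:sphere}, we have $\varphi+\alpha\le3\eps$ on the boundary of $[-j,j]^d$. So the function which equals $(\varphi+\alpha-3\eps)_+$ in this cube and vanishes outside it is a compactly supported profile. Its value at the origin is $(\alpha-3\eps)_+$. Since $\sigma\ge0=\sigma(0)$, the definition of $\kappa$ gives $\int_I\sigma(\nabla\varphi)\ge\kappa(\alpha-3\eps)_+^d$. Hence
\[
\Ent(g)\le t^d\big(s_0(2A)^d-\kappa(\alpha-3\eps)_+^d+2\eps\big).
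\]
The same argument applies to the restriction $g'$ of $h(o')-h(o'+\cdot)$ to $I_t$, with $\alpha':=-m(o')/t$ in place of $\alpha$.

Relative entropy does not increase when we pass from $h$ to the pair $(g,g')$. So Lemma~\ref{lem:pattern}, applied with $L=At$ and error $\eps/(2(2A)^d)$, gives
\begin{align*}
H&\ge\big(2s_0(2A)^d-\eps\big)t^d-\Ent(g)-\Ent(g')\\
&\ge t^d\big(\kappa(\alpha-3\eps)_+^d+\kappa(\alpha'-3\eps)_+^d-5\eps\big)\ \ge\ t^d(\gamma\beta^d-5\eps).
\end{align*}
Here $\beta:=(\alpha+\alpha'-6\eps)_+$, and the last step uses convexity. By \eqref{eq:H} and the inequality $\beta^d\ge1+d(\beta-1)$,
\[
\Lambda(\lambda)-\lambda t=d\gamma t^d(\alpha+\alpha'-1)-H\le t^d\big(d\gamma(\beta-1)-\gamma\beta^d+C\eps\big)\le-(\gamma-C\eps)t^d.
\]
Since $dM\lambda=o(t^d)$, Lemma~\ref{lem:antipode} completes the proof.\qed

\subsection{Range}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
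Fix $\eta\in(0,1)$. By part (b) and a union bound over pairs of vertices,
\[
\P\big(\max f-\min f\ge2(1+\eta)r_n\big)\le n^{2d}\,n^{-2d(1+\eta)^d+o(1)}\to0.
\]
By symmetry, it remains to show that $\max f\ge(1-o(1))r_n$ with high probability.

Let $t:=\lfloor(1-\eta)r_n\rfloor$. Choose $\eps\in(0,\eta)$ so that $(\kappa+3\eps)(1-\eta)^d\le(1-\eta)\kappa$, and take $A$ and $\delta$ from Lemma~\ref{lem:peak}. Choose a family of disjoint translates of $I_t$ which avoid $b$ and whose number is of order $n^d/\log n$. Call a translate \emph{low} if $|f|\le\delta t$ on its boundary. By part (a), each is low with probability $1-o(1)$. So by Markov's inequality, with high probability at least half of them are low.

Condition on $f$ outside the interiors of these cubes. Independently for each low cube, the value at its center is at least $(1-3\eps)t$ with probability at least $n^{-(1-\eta)d}$. Since $n^{\eta d}/\log n\to\infty$, with high probability this happens in some cube. As $\eta$ is arbitrary, the claim follows.
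\end{proof}

\subsection{General boundary conditions}

The comparison below rests on positive association for the absolute value of a homomorphism, which goes back to Benjamini, H\"aggstr\"om and Mossel \cite{BHM00}. We include the short argument.

\begin{lemma}\label{lem:BC}
In the homomorphism or the $1$-Lipschitz model, let $f$ be sampled with a BC $(B,\mu)$ with $\mu\le0$. Then $\P(f(x)\ge1)\le1/2$ for all $x$. Moreover, there is $b\in G$ such that a sample $f_b$ with the one-point BC at $b$ satisfies
\[
\P\big(\max_Yf\ge t\big)\le\P\big(\max_Y|f_b|\ge t-1\big)\qquad\text{for all non-empty }Y\subseteq G\text{ and all }t.
\]
\end{lemma}

\begin{proof}
First consider homomorphisms on any finite connected bipartite graph. For these we prove the bound with $t$ in place of $t-1$. Call a vertex even or odd according to the parity of $f$ there. Let $B'$ be the set of even vertices which lie in $B$ or are adjacent to $B$, and let $f'$ be sampled with zero values on $B'$. We always have $f\le0$ on $B'$ and $f'\ge\mu$ on $B$. So $f\vee f'$ satisfies the BC of $f'$, and $f\wedge f'$ satisfies the BC of $f$. By \eqref{eq:AD} with unit weights, $f'$ stochastically dominates $f$. Since $f'$ is symmetric, $\P(f(x)\ge1)\le1/2$.

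Take $b\in B'$. The possible values $\xi$ of $|f_b|$ are the non-negative homomorphisms vanishing at $b$, which form a distributive lattice. The probability of $\xi$ is proportional to $2^{k(\xi)}$, where $k(\xi)$ is the number of components of $\{\xi>0\}$. This set contains all odd vertices. Adding an even vertex to it lowers the number of components by one less than the number of components adjacent to that vertex. This amount can only decrease as the set grows. Hence $k$ is supermodular, and $|f_b|$ satisfies the FKG inequality. Now $f'$ is distributed as $f_b$ conditioned on the event that $|f_b|=0$ on $B'$, which is decreasing in $|f_b|$. So $|f_b|$ stochastically dominates $|f'|$, and the bound follows.

Now let $f$ be $1$-Lipschitz. The first claim follows from domination by the sample with zero values on $B$. For the second we use Yadin's bijection \cite[Section 2.3]{P17}. It matches $1$-Lipschitz functions $f$ on $G$ with homomorphisms $\hat f$ on $G\times\Z_2$ which are even on a fixed bipartition class. The two values of $\hat f$ above $v$ are $f(v)$ and $f(v)-1$. Under this bijection a non-positive BC becomes a non-positive BC. The one-point BC at the even vertex above $b$ corresponds to the condition $f(b)\in\{0,1\}$. Under that condition $f-f(b)$ is distributed as $f_b$, and $|\hat f|\le|f(v)-f(b)|+1$ above $v$. The claim therefore follows from the homomorphism case on $G\times\Z_2$.
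\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BC}]
Taking $Y=\{x\}$ in Lemma~\ref{lem:BC} gives
\[
\P(f(x)\ge t)\le\min\big(\tfrac12,\ 2\,\P(f_b(x)\ge t-1)\big)\qquad\text{for }t\ge1.
\]
So the two tail bounds follow from Theorem~\ref{thm:main}.

If $\mu\equiv0$ then $f$ is symmetric. The first bound on the range follows from the tail bound by a union bound. The second follows from Lemma~\ref{lem:BC} with $Y=G$ and Theorem~\ref{thm:main}(c), which together give $\max|f|\le(1+o(1))r_n$ with high probability. Finally, if $|B|\le n^d/\log^2n$, then only a vanishing fraction of the cubes in the proof of Theorem~\ref{thm:main}(c) meet $B$. After discarding them, the lower bound proved there applies unchanged.
\end{proof}

\section{Open Questions}\label{sec:open}

\begin{enumerate}
\item Fluctuations of the range: Theorem~\ref{thm:main} gives only the leading order. Is $\range(f)$ concentrated on a bounded number of consecutive integers, as the maximum is for the models of \cite{LMS16}?

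\item Large $M$: We have not tracked the dependence of the constants on $M$. Does $M^d\kappa$ converge as $M\to\infty$, and does Theorem~\ref{thm:main} hold for real-valued Lipschitz functions?

\item Boundary conditions: The proof of Lemma~\ref{lem:BC} is special to homomorphisms and to $M=1$. Does Theorem~\ref{thm:BC} hold for $M\ge2$?

\item Enhanced planar tori: Do parts (b) and (c) of Theorem~\ref{thm:main} have analogues on $\Z_n^2\times\Z_2^{d_0}$ with $d_0$ large? Our use of the Sobolev inequality does not apply there.
\end{enumerate}

\end{document}
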